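\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\re}{{\mathbb R}}
\newcommand{\co}{{\mathbb C}}
\newcommand{\z}{{\mathbb Z}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cU}{{\cal U}}
\newcommand{\tP}{\widetilde\Pi}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}{\noindent{\tt Proof. }}
\newcommand{\epf}{{\hfill $\Box$}\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{defi}{Definition}

\title{Generic finiteness for planar linear systems on graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study linear switching systems on a strongly connected multigraph with a real plane at every vertex. Three classes are treated: orientation-preserving systems, positive systems, and arbitrary pairs of real $2\times2$ matrices. Outside a closed set of Hausdorff codimension one, the joint spectral radius is attained at finitely many dominant products, and there is a Barabanov multinorm whose unit balls are polygons or finite intersections of ellipses. The codimension is sharp. In particular, the pairs of real $2\times2$ matrices that violate the finiteness conjecture form a nowhere dense subset of $\re^8$ of Hausdorff dimension exactly~$7$. This proves Maesumi's conjecture for such pairs.

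\begin{flushright}
\textbf{AMS 2020} {\em subject classification 15A60, 37H15, 37B10, 93C30}
\end{flushright}
\end{abstract}

\section{Introduction}

A discrete linear switching system $x(k)=A(k)\,x(k-1)$ takes its matrices from a given finite family. The fastest growth rate of its trajectories is the {\em joint spectral radius} (JSR) of the family. Cicone, Guglielmi and Protasov~\cite{CGP} developed this theory for systems on graphs, where the matrices are attached to the edges of a directed multigraph and are multiplied along paths. They proved that every irreducible system has a Barabanov multinorm. If the system has a {\em dominant product} with a unique and simple leading eigenvalue, then they obtain a polytope Barabanov multinorm, together with the JSR, in finitely many steps~\cite[Theorems 3, 6 and 7]{CGP}. Their experiments, like those in~\cite{GP13,P}, suggest that almost all systems have dominant products.

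Even a weak form of this statement is a known open problem. Lagarias and Wang~\cite{LW} conjectured that the JSR is always attained at a finite product, called a {\em spectrum maximizing product} (s.m.p.). Bousch and Mairesse~\cite{BM} found counterexamples among pairs of real $2\times2$ matrices. Maesumi~\cite[Conjecture 8]{Ma} then conjectured that Lebesgue almost every family has an s.m.p., and Bochi and Laskawiec~\cite{BL} suggested that the exceptions are also nowhere dense.

To our knowledge, neither assertion was known for pairs of real $2\times2$ matrices. Morris and Sidorov~\cite{MS} and Jenkinson and Pollicott~\cite{JP} analysed families of pairs whose optimal switching laws are Sturmian. The closest result is that of Laskawiec~\cite{L}. He describes four regions of pairs in which there is either an s.m.p.\ of an explicit form or a Sturmian maximizing measure. They contain all nonnegative pairs and all pairs with a nonpositive determinant, but leave out open regions where optimal products need not be Sturmian. For larger families, Bochi and Rams~\cite{BR} proved that the optimal switching laws have zero entropy under domination and non-overlapping hypotheses. In the optimization of Birkhoff averages, periodicity is known to be typical in infinite-dimensional spaces of functions~\cite{C,GSZ,HKL}. Here we can perturb only finitely many matrix entries.

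We prove that the dominance hypothesis holds generically for three classes of planar systems: those with positive determinants on any graph, those with positive entries on any graph, and all real pairs (Theorem~\ref{main}). As~\cite{BL} shows, several dominant products have to be allowed. The exceptional set is closed and has the smallest possible Hausdorff dimension. Higher dimensions, and the remaining planar systems, are not covered (Remark~\ref{r-open}). The proof has four steps.
\smallskip

1. We extend the parameters to a connected complex domain and prove a transversality estimate there (Section~\ref{s-complex}). Estimates of this kind were used by Hochman~\cite{H} and by Solomyak and Takahashi~\cite{ST}.
\smallskip

2. We show that generically the set of extremal paths, a version of Morris's Mather set~\cite{Mo13}, has zero entropy and no overlaps. Convexity of the unit balls then orders it like an interval exchange (Section~\ref{s-extr}). The use of monotonicity follows~\cite{BR}. Passing by transversality to a Sturmian-like structure is also the strategy of Gao, Shen and Zhang~\cite{GSZ} for circle maps.
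\smallskip

3. An aperiodic minimal set of extremal paths imposes analytic equations on the matrices. The main difficulty is to show that these are not all identities, since different products can have identically equal spectra. We continue the equations to Schr\"odinger transfer matrices, where they contradict Kotani's theorem and gap labelling (Sections~\ref{s-acyclic} and~\ref{s-per}).
\smallskip

4. We deduce dominance, its stability, and the shape of the Barabanov multinorms (Section~\ref{s-dom}). Two special cases are treated separately (Section~\ref{s-cases}).
\smallskip

We write $|\cdot|$ for the Euclidean or Hermitian norm, for its operator norm, and for the length of a word. The symbol $\|\cdot\|$ is reserved for multinorms. The constants $C,c>0$ and $\theta\in(0,1)$ may change from line to line.

\section{Planar systems and the main theorem}

Let $G$ be a strongly connected directed multigraph with $m$ edges. A closed path is {\em simple} if it is not a power of a shorter one, and is a {\em cycle} if it repeats no vertex. We exclude the trivial case where $G$ is a single cycle.

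A {\em planar system} $\xi=(A_e)$ assigns a copy of $\re^2$ to each vertex and a real $2\times2$ matrix to each edge, so $\xi\in\re^{4m}$. A graph with one vertex gives the usual families of $m$ matrices. For a path $w=e_1\ldots e_k$ put $\Pi_w=A_{e_k}\cdots A_{e_1}$. By \cite[Section 2 and Theorem 4]{CGP}, the JSR satisfies
$$
\rho(\xi)\ =\ \inf_{k\ge1}\,\max_{|w|=k}|\Pi_w|^{1/k}\ =\ \sup_{\alpha\ {\rm closed}}\rho(\Pi_\alpha)^{1/|\alpha|},
$$
and any norms may be used in the first expression. The two expressions show that $\rho$ is continuous. A closed path attaining the supremum is called an s.m.p. If $\rho(\xi)>0$, we put $\widetilde A_e=A_e/\rho(\xi)$ and $\tP_w=\rho(\xi)^{-|w|}\Pi_w$.

A {\em multinorm} is a choice of a norm at each vertex. It is {\em extremal} if $\|\widetilde A_ev\|\le\|v\|$ for all $e$ and $v$. It is {\em Barabanov} if, in addition, for each $v$ equality holds for some outgoing edge. The system is {\em irreducible} if the only invariant families of subspaces, one at each vertex, are the zero family and the full one. An irreducible system has a Barabanov multinorm~\cite[Theorem 3]{CGP}.

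\begin{defi}
A finite nonempty set $\cM$ of simple closed paths, taken up to cyclic permutation, is dominant for $\xi$ if its members are s.m.p.'s and there is $q<1$ such that $\rho(\tP_\beta)\le q$ for every closed path $\beta$ that is not a power of a member of $\cM$.
\end{defi}

\begin{theorem}\label{main}
Let $\cO\subset\re^{4m}$ be one of the following sets:

{\rm (a)} the systems on $G$ with $\det A_e>0$ for all $e$;

{\rm (b)} the systems on $G$ with positive entries;

{\rm (c)} all pairs of real $2\times2$ matrices ($G$ is a vertex with two loops).

\noindent There is a set $\cN$, closed in $\cO$ and of Hausdorff dimension at most $4m-1$, with the following property. Every $\xi\in\cO\setminus\cN$ is irreducible and has a dominant set $\cM$, which remains dominant for all nearby systems. Moreover, one of two alternatives holds.

{\rm (i)} Each $\Pi_\alpha$, $\alpha\in\cM$, has real eigenvalues of different moduli, and the unit balls of every Barabanov multinorm are polygons. If $\cM$ has one element, the Barabanov multinorm is unique up to a factor.

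{\rm (ii)} The set $\cM$ consists of one cycle, whose product has nonreal eigenvalues. There is a Barabanov multinorm whose unit balls are finite intersections of ellipses.

\noindent The bound $4m-1$ cannot be lowered for any $G$.
\end{theorem}

The proof is completed in Section~\ref{s-end}. Call a subset of $\re^{4m}$ {\em thin} if its Hausdorff dimension is at most $4m-1$. A statement holds for {\em generic} $\xi$ if the exceptions form a thin set. Countable unions of thin sets are thin, and so are zero sets of nonzero analytic functions. Thus, given countably many analytic equations, each one that holds at a generic point holds in a neighbourhood of that point.

\section{Complex perturbations}\label{s-complex}

\subsection{Hyperbolic subshifts}

For a two-sided infinite path $x=(x_k)_{k\in\z}$, let $i(x)$ be the initial vertex of the edge $x_0$. The {\em past} of $x$ is $(x_k)_{k<0}$ and its {\em future} is $(x_k)_{k\ge0}$. Let $T$ be the left shift. A {\em subshift} is a nonempty closed invariant set of sequences, and its {\em words} are their finite segments. A function of $x$ is {\em H\"older} if it changes by at most $C\theta^k$ when $x_{-k},\ldots,x_k$ are kept fixed.

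Let $\eta$ be a system of invertible real or complex matrices. A subshift $X$ is {\em hyperbolic} for $\eta$ if $|\det\Pi_w|\le C\theta^{|w|}|\Pi_w|^2$ for all its words. We recall the standard consequences~\cite{Y,BG,R}. There are continuous transversal line fields $u,s$ on $X$ with
$$
A_{x_0}u(x)=u(Tx),\qquad A_{x_0}s(x)=s(Tx),
$$
such that $\Pi_{x_0\ldots x_{k-1}}$ stretches $s(x)$ at most $C\theta^k$ times as much as $u(x)$. Both fields are H\"older, $u$ depends only on the past, and $s$ only on the future.

Hyperbolicity is equivalent to the existence of a strictly invariant cone field. It therefore persists, with uniform constants, under small complex perturbations of $\eta$. It also persists when $X$ is enlarged to the subshift of finite type consisting of all paths whose words of a fixed large length occur in $X$. The lines $u_\eta(x)$ and $s_\eta(x)$ are holomorphic in $\eta$.

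To the line through $(a,b)$ assign the number $\chi=(a-ib)/(a+ib)$, so that real lines form the unit circle. With $Q(a,b)=a^2+b^2$, put
\begin{equation}\label{f}
f_\eta(x)=\frac12\log\frac{Q(A_{x_0}v)}{Q(v)},\qquad 0\ne v\in u_\eta(x).
\end{equation}
This is the holomorphic extension of $\log(|A_{x_0}v|/|v|)$ from real systems to nearby complex ones, where $Q(v)\neq0$.

\begin{defi}
A chart is a pair $(Y,\Omega)$, where $Y$ is a subshift of finite type and $\Omega\subset\co^{4m}$ is a ball with rational radius and centre in ${\mathbb Q}^{4m}$. We require that $Y$ be hyperbolic for all $\eta\in\Omega$, and that $\chi(u_\eta(x))$, $\chi(s_\eta(x))$ and $f_\eta(x)$ be well defined, bounded, holomorphic in $\eta$, and uniformly H\"older in $x\in Y$.
\end{defi}

There are countably many charts. If $X$ is hyperbolic for a real system $\xi$, then $X\subset Y$ and $\xi\in\Omega$ for some chart.

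\subsection{Systems with invariant discs}

Matrices act on lines by M\"obius maps in the coordinate $y=a/b$. Let $\cD$ be the set of invertible complex systems for which there are closed round discs $D_i$ in the Riemann sphere with $A_eD_i\subset{\rm int}\,D_j$ for every edge $e:i\to j$. Fix distinct real numbers $V_e$ and define the {\em Schr\"odinger system} $S(z)$ by
$$
S_e(z)=\begin{pmatrix}z-V_e&-1\\1&0\end{pmatrix}.
$$
Its products are denoted by $S_w(z)$.

\begin{prop}\label{p-D}
{\rm 1)} The set $\cD$ is open and connected, and the subshift of all paths is hyperbolic for every $\eta\in\cD$.

{\rm 2)} The closure of $\cD$ contains the classes {\rm (a)} and {\rm (b)}, and $S(z)\in\cD$ for ${\rm Im}\,z>0$.

{\rm 3)} For some $\eta\in\cD$, the line $u_\eta(x)$ determines the past of $x$, and $s_\eta(x)$ determines its future.

{\rm 4)} For generic $\xi$ all matrices are invertible, and two closed paths at the same vertex whose products share an eigenline are powers of one path. In particular, $\xi$ and all nearby systems are irreducible.
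\end{prop}

\pf 1) Openness is clear. Changes of bases at the vertices, which form a connected group, turn all the $D_i$ into the unit disc. A M\"obius map sending that disc into its interior is a disc automorphism followed by $y\mapsto a+ry$, where $r>0$ and $|a|+r<1$. The corresponding matrices form a connected set. By the Schwarz lemma, the spherical derivative of $\Pi_w$ on $D_i$ is at most $C\theta^{|w|}$. This derivative is at least $|\det\Pi_w|/|\Pi_w|^2$, which gives hyperbolicity.

2) A real matrix with positive determinant preserves the upper half-plane. Compose it with a M\"obius map close to the identity that sends the closed half-plane, including $\infty$, into its interior. An invertible positive matrix sends the closed right half-plane into its interior. For $S(z)$ use the disc $\{{\rm Im}\,y\ge\frac12{\rm Im}\,z\}\cup\{\infty\}$.

3) Take pairwise disjoint closed discs $D_e$ inside the unit circle and $D_e'$ outside it. Let $A_e$ map the complement of $D_e'$ onto the interior of $D_e$. Then $u(x)\in D_{x_{-1}}$ and $s(x)\in D'_{x_0}$. Invariance of the line fields recovers the other edges one by one.

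4) Two $2\times2$ matrices share an eigenline exactly when their commutator is singular. If $\alpha,\beta$ are not powers of one path, their periodic pasts differ, and so do their periodic futures. For the system in 3), the four eigenlines of $\Pi_\alpha,\Pi_\beta$ are then distinct. Hence $\det(\Pi_\alpha\Pi_\beta-\Pi_\beta\Pi_\alpha)$ is a nonzero polynomial. Such paths exist because $G$ is not a cycle. Finally, a nontrivial invariant family of an invertible system consists of lines, which would be common eigenlines. \epf

We call a real system {\em admissible} if it is invertible and lies in the closure of $\cD$. From now on we consider only charts for which $\Omega$ meets $\cD$. Then $\Omega\cup\cD$ is connected, so analytic identities pass from $\Omega$ to $\cD$.

\subsection{Transversality}

\begin{prop}\label{p-trans}
Let $\cF$ be a bounded family of holomorphic functions on a ball $\Omega\subset\co^{4m}$ with real centre. Suppose that no sequence in $\cF$ tends to zero locally uniformly. Let $\cF_k\subset\cF$ have at most $e^{ak}$ elements, where $a$ is a constant. Then the real points $\xi\in\Omega$ satisfying
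\begin{equation}\label{small}
\liminf_{k\to\infty}\ \frac1k\,\log\min_{F\in\cF_k}|F(\xi)|=-\infty
\end{equation}
form a thin set.
\end{prop}

\pf It suffices to work in a closed real cube inside $\Omega$. Let $M_j$ be the largest modulus at $\xi$ of the partial derivatives of order $j$ of ${\rm Re}\,F$ and ${\rm Im}\,F$. By Montel's theorem and the identity theorem, there are $r\ge1$ and $c>0$ such that $\max_{j\le r}M_j\ge c$ for all $F\in\cF$ and all $\xi$ in the cube.

Fix $0<\gamma<1/3$ and put $h_j=\varepsilon^{\gamma^j}$. If $\varepsilon$ is small and $|F(\xi)|\le\varepsilon$, then $M_0\le h_0$ and $M_j>h_j$ for some $j\le r$. So there is $j<r$ with $M_j\le h_j$ and $M_{j+1}>h_j^\gamma$. Thus $\xi$ lies in one of boundedly many sets
$$
\{\,|g|\le h,\ |\partial_lg|\ge h^\gamma\,\},\qquad h=h_j,
$$
where $g$ is a real function with uniformly bounded $C^2$ norm.

The grid cubes of side $h$ that meet this set lie in $E=\{|g|\le Ch,\ |\partial_lg|\ge h^\gamma/2\}$. Cut a line parallel to the $l$th axis into segments of length $c'h^\gamma$, with $c'$ small. On each segment that meets $E$ we have $|\partial_lg|\ge h^\gamma/4$, so its intersection with $E$ has length at most $Ch^{1-\gamma}$. Hence the grid cubes have total volume at most $Ch^{1-2\gamma}$. The sum of their diameters raised to the power $\sigma=4m-1+3\gamma$ is therefore at most $Ch^\gamma\le C\varepsilon^{\gamma^r}$.

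Take $\varepsilon=e^{-Kk}$ with $K\gamma^r>a$. The sum of these bounds over all $F\in\cF_k$ and all large $k$ converges. A point satisfying (\ref{small}) is covered for infinitely many $k$. So these points have zero $\sigma$-dimensional Hausdorff measure. Now let $\gamma\to0$. \epf

To produce small families $\cF_k$ we count words with short descriptions. A word over a fixed alphabet has {\em size} at most $k$ if it is a prefix of a concatenation of $N$ blocks of length $b$, taken from a list of $M\ge2$ blocks, where $Mb+N\log_2M\le k$. There are at most $e^{Ck}$ such words, and their lengths are at most $k^2$.

\begin{remark}\label{r-size}
{\em Let $X$ have zero topological entropy. Suppose that $|w_n|=O(n)$ and that all subwords of $w_n$ of length at most $n$ occur in $X$. Then $w_n$ has size $o(n)$. Indeed, use the list of all words of $X$ of length $b$. The size is at most $Mb+O(n)\,b^{-1}\log_2M$, and $b^{-1}\log_2 M\to0$ as $b\to\infty$.}
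\end{remark}

\section{Extremal paths}\label{s-extr}

Let $\delta(\xi)$ be the maximum of $|\det\Pi_\alpha|^{1/(2|\alpha|)}$ over the cycles $\alpha$ of $G$. Clearly $\delta(\xi)\le\rho(\xi)$. Equality is treated in subsection~\ref{ss-ell}. Until then, $\xi$ is invertible and irreducible, and $\delta(\xi)<\rho(\xi)$.

Given an extremal multinorm, let $Z$ be the set of two-sided paths all of whose words satisfy $\|\tP_w\|=1$. There are words of norm one of every length, and their subwords also have norm one. So $Z$ is a subshift. Every path splits into cycles and a bounded remainder, hence $|\det\tP_w|\le C(\delta/\rho)^{2|w|}$. Thus $Z$ is hyperbolic.

For $x\in Z$, compactness gives a two-sided trajectory of unit vectors $v_{k+1}=\widetilde A_{x_k}v_k$. The normalized products contract $s$ exponentially. Decomposing $v_{-k}$ along $u$ and $s$ and letting $k\to\infty$, we get $v_0\in u(x)$. For $b\in s(x)$ we also have $\|v_0+b\|\ge\lim_k\|\tP_{x_0\ldots x_k}(v_0+b)\|=1$. Consequently,
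\begin{equation}\label{cal}
\|\widetilde A_{x_0}v\|=\|v\|,\qquad \|v+b\|\ge\|v\|\qquad\mbox{for } v\in u(x),\ b\in s(x).
\end{equation}

Let $\Gamma_i$ be the set of pairs of lines $(u,s)$ such that $s$ is parallel to a support line of the unit ball at vertex $i$ at a boundary point lying on $u$. It is a simple closed curve. To parametrize it, send a boundary point $v$ with outer Euclidean unit normal $\nu$ to the point $v+\nu$ on the boundary of the parallel body, and identify opposite points. By convexity, both $u$ and $s$ turn monotonically, in the same direction, along $\Gamma_i$. In particular, each of them determines the other, apart from countably many values. By (\ref{cal}),
$$
\pi(x)=\bigl(u(x),s(x)\bigr)\ \in\ \Gamma_{i(x)},\qquad x\in Z.
$$

The exceptional sets below are countable unions over charts. They do not depend on the multinorm, so each statement about $Z$ holds for all extremal multinorms at once.

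\begin{prop}\label{p-ent}
For generic admissible $\xi$, the subshift $Z$ has zero topological entropy.
\end{prop}

\pf Take a chart $(Y,\Omega)$ for $Z$ and $\xi$, with $Y$ defined by words of length $l\ge1$. Let $\cF$ consist of the functions
\begin{equation}\label{diff}
\eta\mapsto\chi(u_\eta(x))-\chi(u_\eta(x')),\qquad x,x'\in Y,\quad i(x)=i(x'),\quad x_{-1}\ne x'_{-1}.
\end{equation}
This family is compact, and by parts 1) and 3) of Proposition~\ref{p-D} it does not contain zero. For each word $w$ of $Y$ of length $l$, fix a past $p(w)$ in $Y$ that ends with $w$. Let $\cF_k$ consist of the functions (\ref{diff}) for which the two pasts are $p(w)\alpha'$ and $p(w)\beta'$, with $|\alpha'|=|\beta'|\le k$. By Proposition~\ref{p-trans} and the variational principle, it suffices to derive (\ref{small}) from the existence of an ergodic measure $\mu$ on $Z$ with entropy $h>0$.

Suppose that $(i(x),u(x))$ takes some value with positive probability. By Poincar\'e recurrence, almost every such $x$ has arbitrarily long segments $x_0\ldots x_k$ that are closed paths preserving the same line. By part 4) of Proposition~\ref{p-D}, its future is periodic. Then $\mu$ is periodic, contrary to $h>0$. So the distribution of $(i,u)$ has no atoms, and the same holds for $(i,s)$. Since $\pi(x)\in\Gamma_{i(x)}$, it follows that almost surely $u(x)$ is determined by the future, and $s(x)$ by the past.

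Cut the circle of real lines into arcs of length about $\theta^n$, where $\theta$ is the H\"older rate of $u$ and $s$. Let $U_n$ be the arc containing $u(x)$, and let $W_n=x_{-n}\ldots x_{-1}$. Given $W_n$, there are boundedly many possibilities for $U_n$. Writing $H$ for Shannon entropy, we obtain
$$
H(W_n)+C\ \ge\ H(U_n)+H(W_n\,|\,U_n)\ \ge\ H(U_n)+H(W_n\,|\,\mbox{future})\ =\ H(U_n)+nh.
$$
Thus $H(U_n)=o(n)$. The same argument, with time reversed, applies to $s$. Let $\cP_n$ be the partition of $Z$ by these two arcs and by the word $x_{-l}\ldots x_{-1}$. Then $H(\cP_n)=o(n)$.

Fix an integer $K$. For large $k$,
$$
H(x_0\ldots x_{k-1})\ \ge\ kh\ >\ 2H(\cP_{Kk})+m\log(k+1).
$$
Hence there are $x,x'\in Z$ with the following properties. They lie in one atom of $\cP_{Kk}$, and so do $T^kx,T^kx'$. The words $\alpha=x_0\ldots x_{k-1}$ and $\beta=x'_0\ldots x'_{k-1}$ are different, but use each edge equally often. In particular, $\det\tP_\alpha=\det\tP_\beta$.

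The matrix $\tP_\alpha$ maps a unit vector of $u(x)$ to a unit vector of $u(T^kx)$, and maps $s(x)$ to $s(T^kx)$. These four lines and the determinant determine it up to sign. The dependence on the lines is uniformly Lipschitz, because $u$ and $s$ are uniformly transversal and the determinant is bounded. So $|\tP_\alpha\pm\tP_\beta|\le C\theta^{Kk}$ for a suitable sign.

Remove the longest common suffix of $\alpha,\beta$. The remaining words $\alpha',\beta'$ end at the same vertex with different edges, and $|\tP_{\alpha'}\pm\tP_{\beta'}|\le C^k\theta^{Kk}$. Apply both products to the line $u$ of the past $p(x_{-l}\ldots x_{-1})$. This gives $F\in\cF_k$ with $|F(\xi)|\le C^k\theta^{Kk}$, where $C$ does not depend on $K$. As $K$ is arbitrary, (\ref{small}) follows. \epf

The following notion comes from~\cite{BDD}.

\begin{defi}
A subshift is acyclic if for each of its words $w$, including the empty one, the bipartite graph with an edge $(a,b)$ for every word $awb$ is a forest. Here $a,b$ are letters. A subshift of paths has an acyclic coding if it is the image of an acyclic subshift under a letter-to-letter map that is injective on sequences.
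\end{defi}

\begin{prop}\label{p-order}
For generic admissible $\xi$, the subshift $Z$ is homeomorphic to a compact subset of $\re$ on which $T$ is locally monotone, and $Z$ has an acyclic coding.
\end{prop}

\pf We first show that $\pi$ embeds $Z$ in the disjoint union of the curves $\Gamma_i$. Keep the family (\ref{diff}), but choose $\cF_k$ differently. For each pair of words of equal length and size at most $k$, select one function (\ref{diff}), if there is any, whose two pasts end with these words.

Suppose that $x,x'\in Z$ have the same vertex and the same line $u$, but different pasts. Since the matrices are invertible, after a shift we may assume $x_{-1}\ne x'_{-1}$. By Proposition~\ref{p-ent} and Remark~\ref{r-size}, the last $n$ edges of the two pasts form words of size at most $k=o(n)$. The selected function satisfies $|F(\xi)|\le C\theta^n$, so (\ref{small}) holds. Thus, generically, $(i,u)$ determines the past on $Z$. In the same way $(i,s)$ determines the future, and $\pi$ is an embedding.

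Since $Z$ is totally disconnected, we can cut each $\Gamma_i$ at a point outside $\pi(Z)$ and place the resulting arcs side by side in $\re$. Two nearby points of $Z$ are then ordered by the simultaneous weak order of their lines $u$ and $s$. The map $T$ acts on both lines by the same homeomorphism $A_{x_0}$ of the circle. Hence it is locally increasing or locally decreasing.

By an {\em interval} we mean the intersection of $Z$ with an interval of $\re$. The image of a sufficiently short interval $I$ is an interval. Indeed, if $x$ lies between two points of $TI$, then $T^{-1}x$ is close to $I$, and local monotonicity places it between two points of $I$.

Partition $Z$ into short clopen intervals $I_1,\ldots,I_d$ on which $x_0$ is constant and $T$ is monotone, and code each point by its itinerary. By induction, the set $I_w$ of points whose itinerary begins with $w$ is an interval. The bipartite graph of $w$ is the intersection graph of two partitions of $I_w$ into closed intervals, namely $\{TI_a\cap I_w\}_a$ and $\{I_{wb}\}_b$. If this graph had a circuit, take the interval of the circuit whose right end is leftmost. It meets two intervals of the circuit from the other partition, and the left one of these ends earlier. This is a contradiction. \epf

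\section{Acyclic subshifts}\label{s-acyclic}

\subsection{Currents}\label{ss-cur}

Let $X$ be an acyclic subshift on $d$ letters, with $p(n)$ words of length $n$. Its {\em Rauzy graph} $R_n$ has the words of length $n$ as vertices. Each word of length $n+1$ is an edge from its prefix to its suffix. Let $\cC_n$ be the space of {\em circulations} on $R_n$, that is, of real functions $\zeta$ on its edges such that
$$
\sum_a\zeta(aw)=\sum_b\zeta(wb)\qquad\mbox{for every vertex } w.
$$
Denoting the common value by $\zeta(w)$ defines a projection $\cC_n\to\cC_{n-1}$.

The numbers $\zeta(aw)$ and $\zeta(wb)$ are the vertex sums of the weights $\zeta(awb)$ on a forest. Removing leaves recovers the weights from these sums by subtraction. Hence {\em the projection is injective, and a circulation is integer if its projection is integer}. It follows that $\dim\cC_n\le d$, and that $\cC_{n+1}\to\cC_n$ is bijective for all $n\ge n_0$, for some $n_0\ge1$.

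A {\em current} is a compatible sequence of circulations. Equivalently, it is an invariant finitely additive signed measure on cylinders. Its {\em mass} is $\sum_a\zeta(a)$. A current is determined by its values on letters. For $n\ge n_0$, every circulation on $R_n$ extends to a current, and an integer circulation extends to an integer current.

Now let $X$ be infinite and minimal. Then $R_n$ is strongly connected, so its cycles generate the group of integer circulations, and $\dim\cC_n=p(n+1)-p(n)+1$. Thus $n<p(n)\le dn$ for $n\ge1$. Choose a basis of $\cC_n$ consisting of cycles. Each has length at most $dn$, and we draw two conclusions.

First, these cycles cover all edges. An Euler tour of their sum is a closed walk $\beta_n$ through all edges of $R_n$, with $n<|\beta_n|\le d^2n$. We identify closed walks with the words they spell and put $\omega_n=\beta_n\beta_n$. {\em The subwords of length $n+1$ of $\omega_n$ are exactly those of $X$.}

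Second, the basis projects to linearly independent integer vectors in $\re^d$ with entries at most $dn$. By Cramer's rule, the coordinates of a current $\zeta$ in this basis are $O(n^{d-1})$. Therefore
\begin{equation}\label{poly}
\sum_{|w|=n+1}|\zeta(w)|\ \le\ Cn^d,
\end{equation}
where $C$ depends only on $d$ and on the values of $\zeta$ on letters.

This allows us to integrate H\"older functions against currents, as with Bonahon's transverse distributions~\cite{Bo}. Given $f$, let $f_k$ be constant on each cylinder with coordinates $-k,\ldots,k$ and equal there to one of the values of $f$. By (\ref{poly}), the numbers $\zeta(f_k)$ converge exponentially fast to a limit $\zeta(f)$. Any other exponentially good approximation by functions of these coordinates gives the same limit. In particular, $\zeta(h\circ T-h)=0$ for every H\"older function $h$.

\subsection{A non-vanishing theorem}

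In this subsection we identify a subshift of paths with its acyclic coding. Words, Rauzy graphs and currents refer to the coding.

\begin{theorem}\label{th-rigid}
Let $(Y,\Omega)$ be a chart that meets $\cD$, and let $X\subset Y$ be an infinite minimal subshift with an acyclic coding. Then there is an integer current $\zeta$ of mass zero such that the holomorphic function $\eta\mapsto\zeta(f_\eta)$ is not identically zero on $\Omega$.
\end{theorem}

We need the following facts about the operators $(H_x\psi)_k=\psi_{k+1}+\psi_{k-1}+V_{x_k}\psi_k$; see the survey~\cite{D}. For an ergodic measure $\mu$ on paths, let $N_\mu$ be the integrated density of states, and let $\Lambda_\mu(z)$ be the Lyapunov exponent of $S(z)$.
\begin{itemize}
\item The function $N_\mu$ is a continuous distribution function, and $dN_\mu$ is supported in a bounded interval independent of $\mu$. The Thouless formula $\Lambda_\mu(z)=\int\log|z-t|\,dN_\mu(t)$ holds for all $z\in\co$.
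\item For the periodic measure of a closed path $\alpha$, the measure $dN_\alpha$ is supported on $\{t:|\tr S_\alpha(t)|\le2\}$. Outside this set, $|\alpha|\,N_\alpha(t)$ is an integer.
\item If the potential takes finitely many values and is almost surely not periodic, then $\Lambda_\mu(t)>0$ for Lebesgue almost every real $t$ (Kotani~\cite{K}).
\end{itemize}

For ${\rm Im}\,z>0$, let $(y(x,z),1)$ span the line $u(x)$ of the system $S(z)$. The matrix $S_{x_0}(z)$ maps this vector to $y(x,z)\cdot(y(Tx,z),1)$, and
\begin{equation}\label{cf}
y(Tx,z)=z-V_{x_0}-\frac1{y(x,z)}.
\end{equation}
For large $|z|$ the resulting continued fraction converges uniformly, and
\begin{equation}\label{exp}
\log\frac{y(x,z)}z=\sum_{k\ge1}g_k(x)\,z^{-k}.
\end{equation}
Here $g_k$ is real, depends only on $x_{-k},\ldots,x_{-1}$, and satisfies $|g_k|\le C^k$. Since $\Lambda_\mu(z)=\int\log|y(x,z)|\,d\mu$, the Thouless formula gives
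\begin{equation}\label{mom}
\int t^k\,dN_\mu(t)=-k\int g_k\,d\mu.
\end{equation}

\noindent{\tt Proof of Theorem~\ref{th-rigid}.} Assume the contrary. Integer currents of mass zero span all currents of mass zero, so $\zeta(f_\eta)\equiv0$ for all of these. We will show that a continuous density of states then takes only finitely many values.
\smallskip

{\em Step 1. Closed walks have equal moments.} Let $\zeta$ have mass zero. On $\Omega\cup\cD$ consider
$$
\Phi(\eta)=\zeta(\phi_\eta),\qquad \phi_\eta(x)=\log\frac{|A_{x_0}v|}{|v|},\quad 0\ne v\in u_\eta(x).
$$
Locally in $\eta$, choose a vector $v_\eta(x)\in u_\eta(x)$ by setting one of its coordinates equal to $1$, the choice of the coordinate being locally constant in $x$. Then $A_{x_0}v_\eta(x)=\kappa_\eta(x)\,v_\eta(Tx)$, with $\kappa_\eta$ holomorphic and nonzero. The functions $\phi_\eta$ and $\log|\kappa_\eta|$ differ by $h\circ T-h$ with $h$ H\"older. So $\Phi=\zeta(\log|\kappa_\eta|)$ is pluriharmonic. On $\Omega$, the functions $\phi_\eta$ and ${\rm Re}\,f_\eta$ differ in the same way. Thus $\Phi=0$ on $\Omega$, and hence on $\cD$.

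Taking $\eta=S(z)$ and using (\ref{exp}), we get ${\rm Re}\sum_k\zeta(g_k)z^{-k}=0$ for large $z$ in the upper half-plane. Therefore $\zeta(g_k)=0$ for all $k$.

So all currents of mass one give the same value to $g_k$. By (\ref{mom}), all ergodic measures on $X$ have the same density of states $N$, and hence the same exponent $\Lambda$. Let $\alpha$ be a closed walk in $R_n$, $n\ge n_0$. Its edge counts divided by $|\alpha|$ extend to a current of mass one. For $k\le n$, the value of this current at $g_k$ is the mean of $g_k$ along $\alpha$. Consequently,
\begin{equation}\label{eqmom}
\int t^k\,dN_\alpha=\int t^k\,dN,\qquad 0\le k\le n.
\end{equation}

{\em Step 2. Almost every real $t$ lies in a common gap.} We claim that for almost every $t$ there is an open interval $I\ni t$ on which $|\tr S_\alpha|>2$ for all closed walks $\alpha$ in $R_n$, provided $n$ is large. The argument adapts that of Damanik and Lenz~\cite{DL}.

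The upper left entry of $S_{\omega_n}(t)$ is $\det(t-H_{\omega_n})$, where $H_{\omega_n}$ is the finite Jacobi matrix with potential given by $\omega_n$. For fixed $k$, the normalized trace of $H_{\omega_n}^k$ differs from the $k$th moment of $dN_{\beta_n}$ by $O(1/n)$. By (\ref{eqmom}), the normalized eigenvalue counting measures converge weakly to $dN$. Their logarithmic potentials converge in $L^1_{\rm loc}(\re)$, since $t'\mapsto\log|\cdot-t'|$ is a continuous map into this space. Hence, along a subsequence, for almost every $t$,
\begin{equation}\label{low}
\log|S_{\omega_n}(t)|\ \ge\ |\omega_n|\,\Lambda(t)-o(n).
\end{equation}
The $V_e$ are distinct and $X$ has no periodic point. By Kotani's theorem, we may also assume that $\Lambda=\Lambda(t)>0$.

By the semi-uniform subadditive ergodic theorem~\cite{SS}, the maximal growth rate of $|S_w(t)|$ over words of $X$ is the supremum of the exponents of ergodic measures, which is $\Lambda$. Cut a subword $w$ of $\omega_n$ into blocks of a fixed large length. For every $\varepsilon>0$ and all large $n$ this gives $\log|S_w(t)|\le(\Lambda+\varepsilon)|w|+C_\varepsilon$. Apply this also to the two parts of $\omega_n$ outside $w$, and use (\ref{low}). Along the subsequence we obtain
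$$
\log|S_w(t)|=\Lambda|w|+o(n),
$$
uniformly over subwords $w$ of $\omega_n$. In particular, this holds for all words of $X$ of lengths $k=\lfloor n/2\rfloor$ and $2k$.

Let $ww'$ be a word of $X$ with $|w|=|w'|=k$. The three estimates for $S_w$, $S_{w'}$ and $S_{ww'}$ show that the major axis of the image of the unit disc under $S_w$ makes an angle at least $e^{-o(k)}$ with the most contracted direction of $S_{w'}$. Let $K_w$ be the cone of aperture $e^{-k\Lambda/2}$ about that axis. The matrix $S_{w'}$ stretches the vectors of $K_w$ by at least $e^{k\Lambda-o(k)}$, and sends them within an angle $e^{-2k\Lambda+o(k)}$ of its own major axis.

Fix a large $k$ from the subsequence. Then $S_{w'}$ maps $K_w$ strictly into $K_{w'}$ and more than doubles its vectors. These finitely many conditions persist on an interval $I\ni t$. If $n\ge2k$ and $\alpha$ is a closed walk in $R_n$, the powers of $S_\alpha$ therefore grow exponentially on $I$. This proves the claim.
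\smallskip

{\em Step 3. The gap labels have bounded denominators.} Take $t$ and $I$ as in Step 2. The measures $dN_\alpha$, and their weak limit $dN$, are supported on a fixed bounded interval with $I$ removed. On this set, the Bernstein polynomials of degree $n$ approximate the indicator of $(-\infty,t]$ with error $Ce^{-cn}$. By (\ref{eqmom}),
$$
|N_\alpha(t)-N(t)|\le Ce^{-cn}
$$
for all closed walks $\alpha$ in $R_n$. If $\alpha$ is a cycle, then $N_\alpha(t)$ is a fraction with denominator $|\alpha|\le dn$. Distinct such fractions differ by at least $(dn)^{-2}$. So for large $n$ they all equal one number $\nu_n$.

Let $q_0$ be the length of a fixed cycle of $R_{n_0}$. This cycle extends to an integer current of mass $q_0$, which on $R_n$ is an integer combination of cycles. Hence $q_0$ is an integer combination of their lengths, and $q_0\nu_n\in\z$. Letting $n\to\infty$, we get $q_0N(t)\in\z$ for almost every $t$. This is impossible, because $N$ is continuous and increases from $0$ to $1$. \epf

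\section{Periodicity of extremal paths}\label{s-per}

\begin{prop}\label{p-min}
For generic admissible $\xi$, every minimal subset of $Z$ is a periodic orbit.
\end{prop}

\pf Fix a chart $(Y,\Omega)$, an alphabet of $d$ letters labelled by edges, an integer vector $(c_a)$ with zero sum, and an integer $j\ge1$. There are countably many such choices. Consider all pairs $(X,\zeta)$, where $X$ is an infinite minimal acyclic subshift whose labelled paths lie in $Y$, and $\zeta$ is a current with $\zeta(a)=c_a$. Let $\cF$ consist of the functions $F(\eta)=\zeta(f_\eta)$ for which $\sup|F|\ge1/j$ on the concentric ball of half the radius.

By (\ref{poly}), the family $\cF$ is bounded. If two of the subshifts have the same words of length $n+1$, then their currents agree on these words, because they agree on letters. The two functions then differ by at most $C\theta^n$.

For each word $\omega$ of size at most $k$ and each $n<|\omega|$, select one function of $\cF$, if there is any, whose subshift has the same words of length $n+1$ as $\omega$. This defines $\cF_k$, and Proposition~\ref{p-trans} applies.

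Suppose that $Z$ contains an infinite minimal set $X$. It inherits an acyclic coding from $Z$. Theorem~\ref{th-rigid} gives a current $\zeta$ whose function $F$ belongs to one of the families $\cF$. By (\ref{f}) and (\ref{cal}), on $Z$ we have
$$
f_\xi=\log\rho(\xi)+h\circ T-h,\qquad h(x)=\log\frac{|v|}{\|v\|},\quad 0\ne v\in u(x).
$$
The function $h$ is H\"older and $\zeta$ has mass zero, so $F(\xi)=0$. By Remark~\ref{r-size}, the word $\omega_n$ has size $k=o(n)$. The function selected for $\omega_n$ and $n$ has modulus at most $C\theta^n$ at $\xi$. Thus $\xi$ satisfies (\ref{small}) and lies in a thin set. \epf

Dominance also requires control of the paths that connect periodic orbits.

\begin{defi}
A closed chain in $Z$ is a list of nonperiodic paths of $Z$ of the form $\ldots\alpha_j\alpha_j\gamma_j\alpha_{j+1}\alpha_{j+1}\ldots$, $j=1,\ldots,r$, where $\alpha_{r+1}=\alpha_1$. The subshift $Z$ is elementary if it has finitely many periodic orbits, each of its paths is eventually periodic in both directions, and it has no closed chain.
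\end{defi}

Given a closed chain, let $\lambda_j$ be the leading eigenvalue of $\Pi_{\alpha_j}$ and let $P_j$ be its spectral projector. By (\ref{cal}), the operator $P_{j+1}\tP_{\gamma_j}$ maps a unit leading eigenvector of $\Pi_{\alpha_j}$ to a unit leading eigenvector of $\Pi_{\alpha_{j+1}}$. Hence, with $g=\sum_j|\gamma_j|$,
\begin{equation}\label{chain}
|\lambda_j|^{1/|\alpha_j|}=|\lambda_1|^{1/|\alpha_1|},\qquad
\bigl|\tr(\Pi_{\gamma_r}P_r\cdots\Pi_{\gamma_1}P_1)\bigr|=|\lambda_1|^{g/|\alpha_1|}.
\end{equation}

\begin{prop}\label{p-elem}
For generic admissible $\xi$, the subshift $Z$ is elementary.
\end{prop}

\pf Distinct periodic orbits give linearly independent currents on the acyclic coding of $Z$. So there are at most $d$ of them.

Regard $Z$ as a subset of $\re$, and let $x\in Z$ be nonperiodic. By Proposition~\ref{p-min}, its forward orbit accumulates at a periodic point $p$. Choose a power $T'$ of $T$ that fixes $p$ and is increasing near $p$. After shifting $x$, we may assume that its forward $T'$-orbit accumulates at $p$. Take a point $x'$ of this orbit very close to $p$, and closer than $x$. By monotonicity, either the forward or the backward $T'$-orbit of $x'$ moves monotonically towards $p$. The backward orbit contains $x$, so it is the forward one. Its limit is a periodic point near $p$, hence is $p$. Thus $x$ is eventually periodic in the future. The past is treated in the same way.

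Suppose there is a closed chain. Raising (\ref{chain}) to even powers gives analytic equations in the system, and there are countably many possible chains. For generic $\xi$ these equations hold in a complex ball about $\xi$. This ball meets $\cD$, so (\ref{chain}) holds on $\cD$, and in particular for $S(z)$ with ${\rm Im}\,z>0$.

Let $z$ tend to a real interval $I$ on which $|\tr S_{\alpha_1}|<2$. By (\ref{chain}), all $|\lambda_j|$ tend to one. After shrinking $I$, we have $|\tr S_{\alpha_j}|<2$ on $I$ for all $j$. The leading eigenvectors $(y_j(z),1)$ extend analytically across $I$, with ${\rm Im}\,y_j>0$ there. For $t\in I$ put $v_j=(y_j,1)/\sqrt{{\rm Im}\,y_j}$. The other eigenvector is $\bar v_j$, and $\det(v_j,\bar v_j)=2i$. Write
$$
S_{\gamma_j}(t)\,v_j=a_jv_{j+1}+b_j\bar v_{j+1}.
$$
The matrix is real with determinant one, so $|a_j|^2-|b_j|^2=1$. The second equation of (\ref{chain}) says that $\prod_j|a_j|=1$. Hence all $b_j$ vanish.

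So $S_{\gamma_j}(z)$ maps $y_j(z)$ to $y_{j+1}(z)$ on $I$, and therefore on the upper half-plane. The pasts $\ldots\alpha_j\alpha_j\gamma_j$ and $\ldots\alpha_{j+1}\alpha_{j+1}$ thus have the same function $y(x,\cdot)$. By (\ref{cf}), the behaviour of this function at infinity determines $V_{x_{-1}},V_{x_{-2}},\ldots$ in turn. So the two pasts coincide and the $j$th path is periodic, a contradiction. \epf

\section{Dominance and polygonal multinorms}\label{s-dom}

The next statement does not require admissibility. For unconstrained systems, related criteria for stability and for polytope norms appear in~\cite{Mo10,GP16,P}.

\begin{prop}\label{p-dom}
Let $\xi$ be generic with $\delta(\xi)<\rho(\xi)$, and suppose that $Z$ is elementary for every extremal multinorm. Then all systems near $\xi$ have the same dominant set and satisfy alternative {\rm (i)} of Theorem~\ref{main}.
\end{prop}

\pf For any extremal multinorm, the periodic orbits of $Z$ are exactly the s.m.p.'s. So the set $\cM$ of simple s.m.p.'s of $\xi$ is finite and nonempty. Their products have eigenvalues of different moduli, and this persists near $\xi$. Since $\xi$ is generic, the numbers $\rho(\Pi_\alpha)^{1/|\alpha|}$, $\alpha\in\cM$, remain equal to each other near $\xi$.

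We claim that there are a neighbourhood $U$ of $\xi$, an integer $n$, and $q<1$ with the following property.
\begin{quote}
$(*)$ Take any $\eta\in U$ and any extremal multinorm of $\eta$. If $\beta$ is a closed path and all words of length $n$ in $\ldots\beta\beta\ldots$ satisfy $\|\tP_w\|\ge q$, then $\beta$ is a power of a member of $\cM$.
\end{quote}
Otherwise, we get $\eta_k\to\xi$, multinorms, and paths $\beta_k$ that violate $(*)$ with $n=k$ and $q=1-1/k$. Scale each multinorm so that its maximum on Euclidean unit vectors is one. A subsequence converges to a nonzero family of seminorms satisfying the extremal inequalities for $\xi$. Their kernels form an invariant family, so by irreducibility the limit is an extremal multinorm. Let $Z$ be its subshift. Along a further subsequence, the periodic orbits of $\beta_k$ converge in the Hausdorff metric to a subshift $Z'\subset Z$.

Since $Z$ is elementary, $Z'$ contains a periodic orbit. Let $O$ be any periodic orbit in $Z'$. The sequences $\ldots\beta_k\beta_k\ldots$ follow $O$ for arbitrarily long times, and they leave it because they do not belong to $O$. Place the moment of leaving at the origin and pass to a limit. We get a nonperiodic path of $Z'$ whose past lies on $O$. Its future eventually lies on a periodic orbit of $Z'$. Repeating this produces a closed chain, a contradiction. This proves $(*)$.

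Fix $\eta\in U$ and a Barabanov multinorm of $\eta$. Form the graph whose edges are the paths $w$ of length $n$ with $\|\tP_w\|\ge q$, each going from its prefix to its suffix. By $(*)$, it has finitely many simple closed walks, so each of its strongly connected components that contains an edge is a cycle.

For a unit vector $v$, the Barabanov property gives an infinite path along which the normalized trajectory of $v$ keeps norm one. This path is a walk in our graph. Hence it has the form
$$
\gamma_0\,\alpha_1^{k_1}\,\gamma_1\ldots\alpha_{r-1}^{k_{r-1}}\,\gamma_{r-1}\,\alpha_r\alpha_r\ldots,\qquad\alpha_j\in\cM,
$$
where $r$ and the lengths $|\gamma_j|$ are bounded independently of $v$. In particular, $\alpha_r$ is an s.m.p.\ for $\eta$, and hence so are all members of $\cM$.

If a closed path $\beta$ is not a power of a member of $\cM$, then $\beta^{n+1}$ contains a word of norm less than $q$. Thus $\rho(\tP_\beta)\le q^{1/(n+1)}$, and $\cM$ is dominant for $\eta$.

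Let $P_j$ be the leading spectral projector of $\Pi_{\alpha_j}$. It is the limit of the even powers of $\tP_{\alpha_j}$, so $\|P_j\|\le1$ and
\begin{equation}\label{formula}
\|v\|=\bigl\|P_r\,\tP_{\gamma_{r-1}}\tP_{\alpha_{r-1}}^{\,k_{r-1}}\cdots\tP_{\alpha_1}^{\,k_1}\,\tP_{\gamma_0}v\bigr\|.
\end{equation}
We have $\tP_{\alpha_j}=\pm(P_j+\lambda(I-P_j))$ with $-1<\lambda<1$. Every power $\lambda^k$ lies in the convex hull of $\{1,\lambda,0\}$. So every power of $\tP_{\alpha_j}$ is a convex combination of $\pm I$, $\pm\tP_{\alpha_j}$ and $\pm P_j$.

Substituting this in (\ref{formula}) gives $\|v\|\le\max_R\|Rv\|$. Here $R$ runs over a finite set of operators, independent of $v$, each of rank at most one and norm at most one. The reverse inequality is clear. So the norm at each vertex is the maximum of the moduli of finitely many linear functionals, and its unit ball is a polygon.

If $\cM=\{\alpha\}$, with projector $P$, then (\ref{formula}) gives $\|v\|=\max_\gamma\|P\tP_\gamma v\|$, where $\gamma$ runs over paths to the initial vertex of $\alpha$. The multinorm is then determined by the norm of one leading eigenvector. \epf

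\section{Special cases}\label{s-cases}

\subsection{Systems with $\delta(\xi)=\rho(\xi)$}\label{ss-ell}

\begin{prop}\label{p-ell}
Let $\xi$ be generic with $\delta(\xi)=\rho(\xi)$. Then all systems near $\xi$ have the same dominant set and satisfy alternative {\rm (ii)} of Theorem~\ref{main}.
\end{prop}

\pf For a cycle $\alpha$ put $r=\rho(\Pi_\alpha)^{1/|\alpha|}$. Let $\cU_\alpha$ be the set of invertible systems for which $\Pi_\alpha$ has nonreal eigenvalues and there is a multinorm with three properties: it is Euclidean at the vertices of $\alpha$, the edges of $\alpha$ are similarities of ratio $r$, and all other edges have norm less than $r$. Euclidean norms making the edges of $\alpha$ such similarities can be chosen smoothly in the system. Hence $\cU_\alpha$ is open.

On $\cU_\alpha$ the JSR equals $r$, and $\{\alpha\}$ is dominant, because every other simple closed path uses an edge outside $\alpha$. Keep the norms at the vertices of $\alpha$. At any other vertex use the norm $\sup_\gamma\|\tP_\gamma v\|$, taken over the paths $\gamma$ that first meet $\alpha$ at their last vertex. The new norms do not exceed the old ones, and they form a Barabanov multinorm. Each term of the supremum is a Euclidean norm, and $\|\tP_\gamma\|\le\theta^{|\gamma|}$. So finitely many terms suffice, and (ii) holds on $\cU_\alpha$.

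Now let $\delta(\xi)=\rho(\xi)$, and let the cycle $\alpha$ attain $\delta(\xi)$. Both eigenvalues of $\tP_\alpha$ have modulus one. Generically, $(\tr\Pi_\alpha)^2\ne4\cos^2(\pi t)\det\Pi_\alpha$ for all rational $t$, so $\tP_\alpha$ is conjugate to an irrational rotation. Take an extremal multinorm. The operator $\tP_\alpha$ preserves area and maps the unit ball into itself, so it is an isometry. Hence the norms along $\alpha$ are Euclidean, and the normalized edges of $\alpha$ are isometries.

Let $\xi_\varepsilon$ be obtained by multiplying all other edges by $1-\varepsilon$. By the smooth dependence noted above, there is $c>0$ such that the ball of radius $c\varepsilon$ about $\xi_\varepsilon$ lies in $\cU_\alpha$ for all small $\varepsilon>0$.

Let $E$ be the set of such $\xi$ that do not lie in $\cU_\alpha$. Each point of $E$ is the vertex of an open truncated cone disjoint from $E$. Choose these cones as translates of cones from a countable list, and cut $E$ into pieces of small diameter with a common cone. Each piece lies in a Lipschitz graph over a hyperplane. Thus $E$ is thin. \epf

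\subsection{Pairs with a negative determinant}

Laskawiec~\cite{L} found the s.m.p.'s of these pairs by symmetrization and proved that almost every such pair has only one. We use the same idea to check the hypothesis of Proposition~\ref{p-dom}.

\begin{prop}\label{p-neg}
For a generic pair $\xi=(A,B)$ with $\det B<0$ and $\delta(\xi)<\rho(\xi)$, the subshift $Z$ is elementary for every extremal norm.
\end{prop}

\pf Put $M_k=A^kB$, $k\ge0$. Generically, the numbers $\rho(A)$ and $\rho(M_k)^{1/(k+1)}$ are pairwise distinct. Also, $|\tr(PB)|\ne\rho(A)$ whenever $A$ has eigenvalues of different moduli and leading projector $P$. Indeed, among invertible pairs each of the excluded equalities defines a semialgebraic set that meets every ray $\{(A,cB):c>0\}$ at most once. Normalize so that $\rho(\xi)=1$.

For a traceless matrix $M$, the form $\det(Mv,v')$ is symmetric and has determinant $\det M$. Let $J=AB-BA$, which is generically invertible. The matrices $J$, $JA$, $JB$ are traceless. So $A$ and $B$ are self-adjoint for the form $\langle v,v'\rangle=\det(Jv,v')$.

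If $\det J>0$, this form is definite. In the corresponding Euclidean norm, $A$ and $B$ have norms $\rho(A)$ and $\rho(B)$. One of these equals one and the other is smaller. Call the letter with the smaller norm {\em bad}.

If $\det J<0$, the form $\langle Bv,v'\rangle$ is definite, and every $M_k$ is self-adjoint for it. In this Euclidean norm, $M_k$ has norm $\rho(M_k)\le1$. There are two possibilities.
\begin{itemize}
\item If $\rho(A)=1$, then $|\det A|<1$ and $\rho(M_k)\to|\tr(PB)|\ne1$. So $\sup_k\rho(M_k)<1$. Call all blocks $M_k$ bad.
\item If $\rho(A)<1$, then the runs of $A$ in $Z$ have bounded length, $\rho(M_k)\to0$, and at most one $k$ has $\rho(M_k)=1$. Call the other blocks bad.
\end{itemize}

In each case the bad letters or blocks have Euclidean norm at most some $q<1$. The products along words of $Z$ have norms bounded below, so each path of $Z$ contains boundedly many of them. Hence $Z$ has a single periodic orbit, given by a word $\alpha$, and each path follows this orbit in the far past and the far future.

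A nonperiodic path $\ldots\alpha\alpha\gamma\alpha\alpha\ldots$ in $Z$ would give $\rho(\Pi_\gamma\Pi_\alpha^k)\to1$, by (\ref{chain}). But for large $k$ the cyclic word $\alpha^k\gamma$ contains a bad letter or block, so this spectral radius is at most $q$. Thus there is no closed chain. \epf

\section{Proof of the main theorem and two corollaries}\label{s-end}

\noindent{\tt Proof of Theorem~\ref{main}.} Let $\xi\in\cO$ be generic. If $\delta(\xi)=\rho(\xi)$, apply Proposition~\ref{p-ell}. Otherwise $Z$ is elementary for every extremal multinorm. In cases (a) and (b) this follows from Propositions~\ref{p-D} and~\ref{p-elem}. In case (c), either both determinants are positive, which is case (a), or Proposition~\ref{p-neg} applies. We then use Proposition~\ref{p-dom}.

So every generic point of $\cO$ has an open neighbourhood on which the conclusions hold. The complement $\cN$ of the union of these neighbourhoods is closed in $\cO$ and thin.

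For sharpness, consider the systems with positive entries and positive determinants. They form a connected open subset of $\cO$. Take a cycle $\alpha$ of $G$ and make all other edges sufficiently small. Since $\Pi_\alpha$ has a simple leading eigenvalue, this gives an open set on which $\{\alpha\}$ is dominant. The graph $G$ has at least two cycles, and the dominant set is locally constant outside $\cN$. So $\cN$ disconnects a connected open subset of $\re^{4m}$, which a closed set of Hausdorff dimension less than $4m-1$ cannot do. \epf

\begin{cor}
The pairs of real $2\times2$ matrices without an s.m.p.\ form a nowhere dense subset of $\re^8$ of Hausdorff dimension exactly $7$. For every $m$, almost every $m$-tuple of real $2\times2$ matrices with positive determinants, or with nonnegative entries, has an s.m.p.
\end{cor}

\pf Only the lower bound for the dimension remains to be proved. By~\cite{JP}, there is a nonempty open set of pairs $(A,B)$ for each of which some pair $(A,cB)$, $c>0$, has no s.m.p. The locally Lipschitz map $(A,B)\mapsto(A,B/|B|)$ therefore sends the set of counterexamples onto a set of dimension $7$. \epf

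\begin{cor}
Near every point of $\cO\setminus\cN$, the JSR equals $\rho(\Pi_\alpha)^{1/|\alpha|}$ for a fixed closed path $\alpha$. It is thus real-analytic and locally algebraic on an open dense subset of $\cO$ of full measure.
\end{cor}

\pf Take $\alpha\in\cM$. In both alternatives the eigenvalues of $\Pi_\alpha$ are simple, and they are either real with different moduli or complex conjugate. \epf

\begin{remark}\label{r-open}
{\em Maesumi's conjecture remains open in general. For arbitrary real planar systems, in particular for three or more matrices with a negative determinant among them, the only missing ingredient in our proof is analytic continuation from the given system to $\cD$. For complex matrices and in dimensions three and higher, the order structure of Section~\ref{s-extr} is also lost.}
\end{remark}

\begin{thebibliography}{99}

\bibitem{BDD} V.~Berth\'e, C.~De Felice, F.~Dolce, J.~Leroy, D.~Perrin, C.~Reutenauer, and G.~Rindone, {\em Acyclic, connected and tree sets}, Monatsh. Math., 176 (2015), 521--550.

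\bibitem{BG} J.~Bochi and N.~Gourmelon, {\em Some characterizations of domination}, Math. Z., 263 (2009), 221--231.

\bibitem{BL} J.~Bochi and P.~Laskawiec, {\em Spectrum maximizing products are not generically unique}, arXiv:2301.12574.

\bibitem{BR} J.~Bochi and M.~Rams, {\em The entropy of Lyapunov-optimizing measures of some matrix cocycles}, J. Mod. Dyn., 10 (2016), 255--286.

\bibitem{Bo} F.~Bonahon, {\em Transverse H\"older distributions for geodesic laminations}, Topology, 36 (1997), 103--122.

\bibitem{BM} T.~Bousch and J.~Mairesse, {\em Asymptotic height optimization for topical IFS, Tetris heaps, and the finiteness conjecture}, J. Amer. Math. Soc., 15 (2002), 77--111.

\bibitem{CGP} A.~Cicone, N.~Guglielmi, and V.Yu.~Protasov, {\em Linear dynamical systems on graphs}, arXiv:1607.00415.

\bibitem{C} G.~Contreras, {\em Ground states are generically a periodic orbit}, Invent. Math., 205 (2016), 383--412.

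\bibitem{D} D.~Damanik, {\em Schr\"odinger operators with dynamically defined potentials}, Ergodic Theory Dynam. Systems, 37 (2017), 1681--1764.

\bibitem{DL} D.~Damanik and D.~Lenz, {\em A condition of Boshernitzan and uniform convergence in the multiplicative ergodic theorem}, Duke Math. J., 133 (2006), 95--123.

\bibitem{GSZ} R.~Gao, W.~Shen, and R.~Zhang, {\em Typicality of periodic optimization over an expanding circle map}, arXiv:2501.10949.

\bibitem{GP13} N.~Guglielmi and V.Yu.~Protasov, {\em Exact computation of joint spectral characteristics of linear operators}, Found. Comput. Math., 13 (2013), 37--97.

\bibitem{GP16} N.~Guglielmi and V.Yu.~Protasov, {\em Invariant polytopes of sets of matrices with application to regularity of wavelets and subdivisions}, SIAM J. Matrix Anal. Appl., 37 (2016), 18--52.

\bibitem{HKL} Z.~Hao, I.~Koval, and Z.~Li, {\em Prevalence of the periodicity of maximizing measures}, arXiv:2611.34744.

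\bibitem{H} M.~Hochman, {\em On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math., 180 (2014), 773--822.

\bibitem{JP} O.~Jenkinson and M.~Pollicott, {\em Joint spectral radius, Sturmian measures and the finiteness conjecture}, Ergodic Theory Dynam. Systems, 38 (2018), 3062--3100.

\bibitem{K} S.~Kotani, {\em Jacobi matrices with random potentials taking finitely many values}, Rev. Math. Phys., 1 (1989), 129--133.

\bibitem{LW} J.C.~Lagarias and Y.~Wang, {\em The finiteness conjecture for the generalized spectral radius of a set of matrices}, Linear Algebra Appl., 214 (1995), 17--42.

\bibitem{L} P.~Laskawiec, {\em Partial classification of spectrum maximizing products for pairs of $2\times2$ matrices}, arXiv:2406.16680.

\bibitem{Ma} M.~Maesumi, {\em Optimal norms and the computation of joint spectral radius of matrices}, Linear Algebra Appl., 428 (2008), 2324--2338.

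\bibitem{Mo10} I.D.~Morris, {\em Criteria for the stability of the finiteness property and for the uniqueness of Barabanov norms}, arXiv:0909.2800.

\bibitem{Mo13} I.D.~Morris, {\em Mather sets for sequences of matrices and applications to the study of joint spectral radii}, Proc. London Math. Soc., 107 (2013), 121--150.

\bibitem{MS} I.D.~Morris and N.~Sidorov, {\em On a devil's staircase associated to the joint spectral radii of a family of pairs of matrices}, J. Eur. Math. Soc., 15 (2013), 1747--1782.

\bibitem{P} V.Yu.~Protasov, {\em The Barabanov norm is generically unique, simple, and easily computed}, SIAM J. Control Optim., 60 (2022), 2246--2267.

\bibitem{R} D.~Ruelle, {\em Analyticity properties of the characteristic exponents of random matrix products}, Adv. Math., 32 (1979), 68--80.

\bibitem{ST} B.~Solomyak and Y.~Takahashi, {\em Diophantine property of matrices and attractors of projective iterated function systems in $\mathbb{RP}^1$}, arXiv:1902.11059.

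\bibitem{SS} R.~Sturman and J.~Stark, {\em Semi-uniform ergodic theorems and applications to forced systems}, Nonlinearity, 13 (2000), 113--143.

\bibitem{Y} J.-C.~Yoccoz, {\em Some questions and remarks about $SL(2,\re)$ cocycles}, in: Modern Dynamical Systems and Applications, Cambridge University Press, 2004, 447--458.

\end{thebibliography}
\end{document}
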